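# Horn's Inequalities for Products of Macdonald–Koornwinder Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stanley conjectured in 1989 that a structure constant of the Jack polynomials vanishes exactly when the corresponding Littlewood–Richardson coefficient does. We prove this conjecture and its analog for Macdonald polynomials. For an arbitrary root system, including the Koornwinder case, we show that the triples of weights with nonzero structure constant generate the eigencone of the associated compact group. The proof uses truncated constant terms in several variables, which resemble the truncated divided differences of the theory of quasi-polynomials.

*2020 Mathematics Subject Classification:* 33D52; 05E05; 15A42

## 1 Introduction

**1.1.** The structure constants of the Jack and Macdonald polynomials deform the Littlewood–Richardson coefficients. Stanley [St, Section 8] made three conjectures about the Jack case. Suitably normalised, the structure constants should be polynomials with nonnegative coefficients. They should vanish if and only if the Littlewood–Richardson coefficient vanishes. Finally, they should factorise when that coefficient is one. In this paper we prove the second conjecture, its $(q,t)$-analog, and an extension to all root systems. We do not prove the other two conjectures.

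By the work of Klyachko [Kl] and Knutson and Tao [KT], the nonzero Littlewood–Richardson coefficients are characterised by Horn's inequalities for the eigenvalues of sums of Hermitian matrices; see [Fu]. For the deformed coefficients, these inequalities were known at special parameter values. Products of zonal polynomials sit inside tensor products of representations. At $q=0$ one has Hall polynomials [M1, Chapter II], and for general root systems one has the results of Kapovich, Leeb and Millson [KLM] on triangles in buildings. These arguments use a group or a building that exists only for the special parameters.

For generic parameters there are the Pieri rules [M1, Chapter VI] and product formulas for particular families of partitions, such as [Na]. Yip's alcove walk rule [Y] applies to all weights, but its terms have both signs. To our knowledge, the vanishing problem has remained open for generic parameters.

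The rest of the introduction states the results in types A and BC and describes the method. Section 2 contains the preliminaries. In Section 3 we write a Macdonald–Koornwinder polynomial as a Weyl group sum of terms with small Newton polytopes. In Section 4 we introduce truncated constant terms. The main theorem is proved in Section 5.

**1.2.** Let $P_\lambda(x;q,t)$ be the monic Macdonald symmetric functions, and write
$$P_\lambda P_\mu=\sum_\nu f_{\lambda\mu}^\nu(q,t)P_\nu,\qquad f_{\lambda\mu}^\nu(q,t)\in\mathbb Q(q,t).$$
Setting $t=q^\vartheta$ and letting $q\to1$ gives the structure constants $f^\nu_{\lambda\mu}(\vartheta)\in\mathbb Q(\vartheta)$ of the Jack polynomials. The Littlewood–Richardson coefficient is $c_{\lambda\mu}^\nu=f_{\lambda\mu}^\nu(q,q)=f_{\lambda\mu}^\nu(1)$.

**Theorem A.** *Let $\lambda,\mu,\nu$ be partitions with at most $n$ parts. If $f_{\lambda\mu}^\nu(q,t)\neq0$, then there are Hermitian $n\times n$ matrices $A,B$ such that $A$, $B$ and $A+B$ have spectra $\lambda$, $\mu$ and $\nu$.*

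**Theorem B.** *For partitions $\lambda,\mu,\nu$,*
$$f_{\lambda\mu}^\nu(q,t)\neq0\iff f_{\lambda\mu}^\nu(\vartheta)\ne0\iff c_{\lambda\mu}^\nu\neq0 .$$

The second equivalence is Stanley's conjecture. Theorem A is the type A case of Theorem 5.2, and Theorem B is derived from it in Section 5.

**1.3.** Now let $f_{\lambda\mu}^\nu\in\mathbb Q(q,t,a,b,c,d)$ be the structure constants of the Koornwinder polynomials in $n$ variables. We say that a real skew-symmetric matrix of size $2n+1$ has type $\lambda$ if its eigenvalues are $0,\pm i\lambda_1,\dots,\pm i\lambda_n$.

**Theorem C.** *If $f_{\lambda\mu}^\nu\ne0$, then there are real skew-symmetric matrices $A,B$ such that $A$, $B$ and $A+B$ have types $\lambda$, $\mu$ and $\nu$. Conversely, if such matrices exist, then $f_{N\lambda,N\mu}^{N\nu}\neq0$ for some $N\geq1$.*

This is the Koornwinder case of Theorem 5.2.

**1.4.** The truncation in our method resembles that in the truncated divided difference operators of Sahi, Stokman and Venkateswaran [SSV] and their nonreduced versions due to Stokman [S]. These act on monomials with real exponents $y$, in the reduced case by
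$$\nabla_\alpha(x^y)=\frac{1-x^{-\lfloor\langle y,\alpha^\vee\rangle\rfloor\alpha}}{1-x^\alpha}\,x^y. \tag{1.1}$$
A geometric series is cut off at a real point here, and the multiplier is locally constant in that point. We cut off expansions of rational functions in several variables at a real point $y$, which may move independently of the exponents. This gives a functional $J_y$ whose rank one case reproduces (1.1).

For $t=q^k$ we write a structure constant as a sum of values of these functionals. The sum depends on three real points. We move the points, without changing the sum, to a region where it is visibly zero.

Two ideas are borrowed. The decomposition in Section 3 is Chalykh's generalised Weyl formula [Ch, CE], obtained in type A by Etingof and Styrkas [ES]. We include a proof in the form that we need. The deformation argument is modelled on Szenes and Vergne's proof [SV] that quantisation commutes with reduction, which builds on Paradan's work on wall crossing [Pa]. In the present setting their theorem concerns Weyl characters, that is, $k=1$.

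## 2 Preliminaries

### 2.1 Root systems and quasi-polynomials

Let $\Phi$ be an irreducible reduced root system spanning a Euclidean space $E$. Let $W$ be its Weyl group, $w_0$ the longest element, $\Phi^+$ the positive roots and $B_0$ the simple roots. Write $Q$ for the root lattice and $Q^+=\mathbb Z_{\ge0}B_0$. We write $\mu\le\lambda$ if $\lambda-\mu\in Q^+$. The indicator function of a set $C$ is $\chi_C$.

A *quasi-polynomial* is a finite linear combination of monomials $x^y$ with $y\in E$. Its *support* is the set of exponents that occur. Let $\Lambda$ be the weight lattice, except in the Koornwinder case, where $\Phi$ has type $\mathrm B_n$ and $\Lambda=\mathbb Z^n$. We write $\mathrm{CT}$ for the constant term on $\mathbb C[\Lambda]$, and $m_\lambda=\sum_{\mu\in W\lambda}x^\mu$. For $\alpha\in\Phi$, an *$\alpha$-line* is a coset $\mu+\mathbb Z\alpha$ in $\Lambda$. The reflection $s_\alpha$ preserves every $\alpha$-line.

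An *exponential polynomial* on $\Lambda$ is a finite sum of products of a polynomial function and a character $\Lambda\to\mathbb C^\times$.

**Lemma 2.1.** *An exponential polynomial is zero if it vanishes at all sufficiently large lattice points of a nonempty open cone.*

*Proof.* Its translates span a finite-dimensional space. Hence there is a finite subset of $\Lambda$ on which no nonzero element of this space vanishes identically. The large lattice points of the cone contain a translate of this subset. ∎

### 2.2 Macdonald–Koornwinder polynomials

In the Macdonald case, put
$$\delta_\alpha(z)=\frac{(z;q_\alpha)_\infty}{(t_\alpha z;q_\alpha)_\infty}.$$
Here $t_\alpha$ depends only on the length of $\alpha$. Either $q_\alpha=q$ for all roots, or $q_\alpha=q^{\|\alpha\|^2}$ with the short roots normalised to length one. In the Koornwinder case we use this formula, with $q_\alpha=q$, for the roots $\pm\epsilon_i\pm\epsilon_j$. For the short roots $\pm\epsilon_i$ we put
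$$\delta_\alpha(z)=\frac{(z^2;q)_\infty}{(az,bz,cz,dz;q)_\infty}.$$
Set
$$\Delta^+=\prod_{\alpha\in\Phi^+}\delta_\alpha(x^\alpha),\qquad \Delta=\prod_{\alpha\in\Phi}\delta_\alpha(x^\alpha),\qquad \Delta_\alpha=\delta_\alpha(x^\alpha)\delta_\alpha(x^{-\alpha}).$$

**Definition 2.2.** The parameters are *integral* if $0<q<1$ and the following conditions hold.

1. We have $t_\alpha=q_\alpha^{k_\alpha}$ with integers $k_\alpha\geq1$.
2. In the Koornwinder case, $(a,b,c,d)=(q^{l_1},-q^{l_2},q^{l_3+1/2},-q^{l_4+1/2})$ with integers $l_j\ge1$. For short $\alpha$ we then put $k_\alpha=l_1+l_2+l_3+l_4$.
3. If there are two root lengths, then $k_{\rm short}\geq k_{\rm long}$.

The integral parameters are Zariski dense. Indeed, $q$ ranges over an interval, and the allowed exponents include all large lattice points of an open cone.

For integral parameters, $\delta_\alpha$ is a polynomial of degree $k_\alpha$ with constant term one. Its zeros are simple, real, and of absolute value at least one. We put
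$$\rho_k=\tfrac12\sum_{\alpha\in\Phi^+}k_\alpha\alpha,\qquad r(\eta)=\tfrac12\sum_{\alpha\in\Phi^+}k_\alpha|\langle\alpha,\eta\rangle|,$$
$$Z=\{y\in E\mid\langle y,\eta\rangle\le r(\eta)\text{ for all }\eta\in E\}.$$
The polytope $Z$ is $W$-invariant and $Z=-Z$. For dominant $\eta$ we have $r(\eta)=\langle\rho_k,\eta\rangle$.

We use the following facts from [M2, Ko] about the polynomials $P_\lambda$, indexed by the dominant $\lambda\in\Lambda$.

**(P1)** We have $P_\lambda=m_\lambda+\sum_{\mu<\lambda}u_{\lambda\mu}m_\mu$, where the $u_{\lambda\mu}$ are rational functions of the parameters. They are regular at integral parameters. At a suitable value of the parameters, the $P_\lambda$ specialise to the Weyl characters of $\Phi$.

**(P2)** At integral parameters, the $P_\lambda$ are pairwise orthogonal for the positive definite form $(f,g)=\mathrm{CT}(f(x)g(x^{-1})\Delta)$ on real Laurent polynomials. Moreover $P_\lambda(x^{-1})=P_{\lambda^*}(x)$, where $\lambda^*=-w_0\lambda$.

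**(P3)** Let $T_\pi x^y=q^{\langle y,\pi\rangle}x^y$. There is a nonzero dominant vector $\pi$ such that every $P_\lambda$ is an eigenfunction of
$$D=\sum_{w\in W}w\!\left(\frac{T_\pi\Delta^+}{\Delta^+}\right)(T_{w\pi}-1).$$
This is Macdonald's minuscule or quasi-minuscule operator, or Koornwinder's operator.

The structure constants are defined by $P_\lambda P_\mu=\sum_\nu f^\nu_{\lambda\mu}P_\nu$. At integral parameters,
$$f_{\lambda\mu}^\nu\,(P_\nu,P_\nu)=\mathrm{CT}(P_\lambda P_\mu P_{\nu^*}\Delta).\tag{2.1}$$

### 2.3 The eigencone

Let $K$ be the simply connected compact group with root system $\Phi$. We identify $E$ with $i\,\mathrm{Lie}(T)$, for a maximal torus $T$, so that $y\in E$ acts on a vector of weight $\mu$ by $\langle\mu,y\rangle$.

Let $U\subseteq E$ be a subspace spanned by roots, and put $\Psi=\Phi\cap U$. Let $W_\Psi$ be its Weyl group and $K_\Psi\subseteq K$ the connected semisimple subgroup with root system $\Psi$. This subgroup fixes $U^\perp$ pointwise. Define
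$$\Gamma_\Psi=\Bigl\{(y_1,y_2,y_3)\in E^3\;\Big|\;\sum_i\mathrm{Ad}(g_i)y_i\in U^\perp\text{ for some }g_1,g_2,g_3\in K_\Psi\Bigr\}.$$
This set is closed and $W_\Psi^3$-invariant. Note that $\Gamma_\varnothing=E^3$. The dominant triples in $\Gamma_\Phi$ form the *eigencone* $\Gamma$. We use two standard facts; see [BS, Ku].

**(E1)** The $\Psi$-dominant triples in $\Gamma_\Psi$ form a closed convex cone.

**(E2)** If $(\lambda,\mu,\nu^*)\in\Gamma\cap\Lambda^3$, then the irreducible representation $V_{N\nu}$ occurs in $V_{N\lambda}\otimes V_{N\mu}$ for some $N\geq1$.

The next lemma is the reason for condition 3 in Definition 2.2.

**Lemma 2.3.** *Let $y_1,y_2,y_3$ be regular and dominant, let $u_1,u_2,u_3\in W$, and let $\omega\in E$. Suppose that $\sum_i\mathrm{Ad}(g_i)u_iy_i=0$ for elements $g_i\in K$ that fix $\omega$. Then*
$$|\langle u_1\rho_k+u_2\rho_k+u_3\rho_k,\omega\rangle|\le r(\omega).$$

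*Proof.* The function $k$ is a nonnegative combination of the indicator functions of $\Phi$ and of the set of short roots. So we may assume that $k=\chi_\Theta$, where $\Theta$ is one of these two sets. There is a unitary representation $V$ of $K$ whose nonzero weights are the elements of $\Theta$, each with multiplicity one.

For $j>0$, let $V_j$ be the $j$-eigenspace of $\omega$ in $V$, and let $d_j=\dim V_j$. The elements $\mathrm{Ad}(g_i)u_iy_i$ act on $V_j$ by three invertible Hermitian operators with sum zero. The number of positive eigenvalues of the $i$th operator is
$$p_{ij}=\#\{\alpha\in\Theta\mid\langle\alpha,\omega\rangle=j,\ \langle\alpha,u_iy_i\rangle>0\}.$$
The three positive subspaces intersect in zero, and so do the three negative subspaces. Hence $d_j\le\sum_ip_{ij}\le2d_j$, that is, $|\sum_i(2p_{ij}-d_j)|\le d_j$. The claim now follows from
$$\langle u_i\rho_k,\omega\rangle=\tfrac12\sum_{j>0}j(2p_{ij}-d_j),\qquad r(\omega)=\tfrac12\sum_{j>0}jd_j.\qquad∎$$

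## 3 Quasi-polynomial eigenfunctions and the Weyl formula

In Sections 3 and 4 the parameters are integral. For $\Psi$ as in Section 2.3, put $\Delta_\Psi=\prod_{\alpha\in\Psi}\delta_\alpha(x^\alpha)$.

**Definition 3.1.** A Laurent polynomial $h\in\mathbb C[\Lambda]$ is *$\Psi$-admissible* if $\Delta_\alpha$ divides $h+s_\alpha h$ for all $\alpha\in\Psi$.

This property is preserved by $W_\Psi$. The $\Delta_\alpha$ for distinct positive roots are coprime. Summing over the cosets of each $\{1,s_\alpha\}$ therefore gives
$$\Delta_\Psi^{-1}\sum_{w\in W_\Psi}wh\in\mathbb C[\Lambda]\qquad\text{for }\Psi\text{-admissible }h.\tag{3.1}$$

**Proposition 3.2** (cf. [Ch, CE])**.** *For every dominant $\lambda\in\Lambda$ there is a $\Phi$-admissible $h_\lambda$, with support in $\lambda+\rho_k+Z$, such that $\sum_{w\in W}wh_\lambda$ is a nonzero multiple of $\Delta P_\lambda$.*

*Proof.* **Step 1: a series for real $\lambda$.** Expand the coefficients of $D$ as power series in the $x^\alpha$, $\alpha\in\Phi^+$. The coefficient indexed by $w$ has constant term $q^{\langle\rho_k,\pi-w\pi\rangle}$. Thus $Dx^y=\varepsilon(y)x^y+{}$higher terms, where
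$$\varepsilon(y)=q^{\langle\rho_k,\pi\rangle}\bigl(e(y-\rho_k)-e(-\rho_k)\bigr),\qquad e(y)=\sum_{w\in W}q^{\langle y,w\pi\rangle}.$$
The lowest exponent of $P_\lambda$ is $w_0\lambda$. So its eigenvalue is $\varepsilon(w_0\lambda)=\varepsilon(\lambda+2\rho_k)$.

The function $e$ is strictly convex and $W$-invariant, so its gradient at a dominant point is dominant. It follows that $e(y+\gamma)>e(y)$ for dominant $y$ and $0\ne\gamma\in Q^+$. Hence, for every real dominant $\lambda$, recursion on $\gamma$ gives a unique series
$$h_\lambda=\sum_{\gamma\in Q^+}b_\gamma(\lambda)x^{\lambda+\gamma},\qquad b_0=1,$$
such that $h_\lambda/\Delta$ is an eigenfunction of $D$ with eigenvalue $\varepsilon(\lambda+2\rho_k)$. On $\Lambda$, each $b_\gamma$ is a quotient of exponential polynomials. The denominator does not vanish at any dominant $\lambda$.

**Step 2: large weights.** In Steps 2 and 3, let $\lambda\in\Lambda$ be large and lie in a narrow open cone around a fixed regular dominant vector $\lambda_0$.

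For dominant $\mu$, the coefficient of $x^\mu$ in $\Delta P_\lambda$ is $(P_\lambda,m_\mu)/|W\mu|$. By (P2), it vanishes unless $\mu\geq\lambda$, and it is nonzero for $\mu=\lambda$. All exponents of $\Delta P_\lambda$ are at most $\lambda+2\rho_k$. Therefore $\Delta P_\lambda$ is a nonzero multiple of $\sum_wwh$, where $h=x^\lambda+\cdots$ satisfies
$$\mathrm{supp}(h)\subseteq\{\mu\mid\lambda\le\mu\le\lambda+2\rho_k\}.\tag{3.2}$$

Clear the denominators in the operator $(D-\varepsilon(\lambda+2\rho_k))\circ\Delta^{-1}$. The resulting operator moves exponents by an amount bounded independently of $\lambda$. It kills $\sum_wwh$, and the supports of the $wh$ are far apart, so it kills $h$. Hence $h=h_\lambda$.

Next, divisibility by $\Delta_\alpha$ can be tested on each $\alpha$-line separately. A line meets a sphere in at most two points, so $\lambda_0+\mathbb R\alpha$ meets $W\lambda_0$ only in $\lambda_0$ and $s_\alpha\lambda_0$. Thus an $\alpha$-line that meets the support of $h$ or of $s_\alpha h$ meets the support of no other $wh$. Since $\Delta_\alpha$ divides $\sum_wwh$, it divides $h+s_\alpha h$.

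**Step 3: the support.** Let $\alpha\in\Phi^+$. Write a nonzero component of $h$ on an $\alpha$-line as $x^\mu p(x^\alpha)$, where $p$ is a polynomial with $p(0)\neq0$. We claim that $\deg p\geq k_\alpha$.

Put $N=\langle\mu,\alpha^\vee\rangle$, which is large. By Step 2,
$$F(z)=p(z)+z^{-N}p(z^{-1})\tag{3.3}$$
is divisible by $\delta_\alpha(z)\delta_\alpha(z^{-1})$. Suppose that $\deg p<k_\alpha$, and scale $p$ so that its largest coefficient has absolute value one. Let $\zeta$ be a zero of $\delta_\alpha$. If $|\zeta|>1$, then $F(\zeta)=0$ gives $p(\zeta)=O(|\zeta|^{-N})$. If $\zeta=\pm1$, then $F'(\zeta)=0$ gives $p(\zeta)=O(1/N)$. For large $N$ this contradicts Lagrange interpolation at the $k_\alpha$ zeros of $\delta_\alpha$. The claim follows.

Now consider the piecewise linear function
$$G(\eta)=\max_{\mu\in\mathrm{supp}(h)}\langle\mu-\lambda-\rho_k,\eta\rangle-r(\eta).$$
The function $r$ is linear away from the hyperplanes $\alpha^\perp$, and its gradient jumps by $k_\alpha\alpha$ across $\alpha^\perp$. At a generic point of $\alpha^\perp$, the maximum is attained on the whole intersection of $\mathrm{supp}(h)$ with one $\alpha$-line. By the claim, the gradient of the maximum jumps there by at least $k_\alpha\alpha$.

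So $G$ is convex. It is positively homogeneous, hence subadditive. By (3.2), $G\le0$ on dominant and on antidominant vectors. Every vector is a sum of two such vectors, so $G\le0$ everywhere. This means that $\mathrm{supp}(h)\subseteq\lambda+\rho_k+Z$.

**Step 4: all dominant weights.** We have shown that $b_\gamma(\lambda)=0$ for $\gamma\notin\rho_k+Z$, for all large lattice points $\lambda$ of an open cone. By Lemma 2.1, this holds for all dominant $\lambda\in\Lambda$.

Admissibility consists of finitely many conditions: the functions (3.3) vanish at the zeros of $\delta_\alpha(z)\delta_\alpha(z^{-1})$, with multiplicity. After clearing the denominators of the $b_\gamma$, each condition says that an exponential polynomial in $\lambda$ vanishes. So Lemma 2.1 also shows that $h_\lambda$ is $\Phi$-admissible for all dominant $\lambda\in\Lambda$.

By (3.1), $P=\Delta^{-1}\sum_wwh_\lambda$ is a $W$-invariant Laurent polynomial. The exponents of $\sum_w wh_\lambda$ are at most $\lambda+2\rho_k$, so those of $P$ are at most $\lambda$. For dominant $\mu\le\lambda$,
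$$(P,m_\mu)=|W|\,\mathrm{CT}\bigl(h_\lambda(x)\, m_\mu(x^{-1})\bigr).$$
All exponents of $h_\lambda$ are at least $\lambda$. So this number is zero for $\mu<\lambda$ and equals $|W|$ for $\mu=\lambda$. By (P2), $P$ is a nonzero multiple of $P_\lambda$. ∎

**Remark 3.3.** For real $\lambda$, the series $h_\lambda$ also terminates. Up to a scalar and a Weyl denominator, this quasi-polynomial is Chalykh's Baker–Akhiezer function.

## 4 Truncated constant terms

### 4.1 Definition and wall crossing

Fix $U$ and $\Psi=\Phi\cap U$ as in Section 2.3. Let $B$ be a base of $\Psi$, that is, any system of simple roots. Every $f\in\mathbb C[\Lambda][\Delta_\Psi^{-1}]$ expands as a Laurent polynomial times a power series in the $x^{-\beta}$, $\beta\in B$. We write $\mathrm{CT}_B(f)$ for the constant term of this expansion.

Let $|B|$ be obtained from $B$ by replacing each root outside $\Phi^+$ by its negative, and let $\mathrm{neg}(B)$ be the number of roots replaced. For a basis $A$ of $U$, put
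$$C(A)=U^\perp+\sum_{\beta\in A}\mathbb R_{>0}\beta .$$
A *$\Psi$-wall* is a hyperplane of $U$ spanned by roots. We call $y\in E$ *$\Psi$-generic* if its orthogonal projection to $U$ lies on no $\Psi$-wall.

**Definition 4.1.** The *constant term truncated at* a $\Psi$-generic point $y$ is
$$J_y^\Psi(f)=\sum_B(-1)^{\mathrm{neg}(B)}\chi_{C(|B|)}(y)\,\mathrm{CT}_B(f),$$
where $B$ runs over all bases of $\Psi$.

It is locally constant in $y$. For $\Psi=\varnothing$ it is the ordinary constant term. The signs are those of Lawrence's decomposition of a polytope into polarised cones [La].

**Remark 4.2.** Let $\Psi=\{\pm\alpha\}$ with $\alpha\in\Phi^+$. Then $\mathrm{CT}_{\{\alpha\}}-J^\Psi_y$ equals $\mathrm{CT}_{\{-\alpha\}}$ if $\langle y,\alpha\rangle>0$, and equals $\mathrm{CT}_{\{\alpha\}}$ otherwise. For $s\in\mathbb R\setminus\mathbb Z$ this gives
$$\sum_{j\in\mathbb Z}\bigl(\mathrm{CT}_{\{\alpha\}}-J^\Psi_{-(s+j)\alpha}\bigr)\!\left(\frac{x^{-j\alpha}}{1-x^\alpha}\right)x^{j\alpha}=\frac{1-x^{-\lfloor s\rfloor\alpha}}{1-x^\alpha}.$$
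For $s=\langle y,\alpha^\vee\rangle$, the right-hand side is the multiplier in (1.1).

Let $U'$ be a $\Psi$-wall with unit normal $\omega\in U$, and put $\Psi'=\Phi\cap U'$. Each base $B'$ of $\Psi'$ extends to exactly two bases $B'_\pm=B'\cup\{\beta_\pm\}$ of $\Psi$, with $\pm\langle\beta_\pm,\omega\rangle>0$. The vector $\pm\omega$ is dominant for $B'_\pm$.

**Lemma 4.3.** *Suppose that the projection of $y_0$ to $U$ lies on $U'$ and on no other $\Psi$-wall. Let $y_\pm$ be points close to $y_0$ with $\pm\langle y_\pm,\omega\rangle>0$. Then*
$$J_{y_+}^\Psi(f)-J_{y_-}^\Psi(f)=\sum_{B'}(-1)^{\mathrm{neg}(B')}\chi_{C(|B'|)}(y_0)\bigl(\mathrm{CT}_{B'_+}(f)-\mathrm{CT}_{B'_-}(f)\bigr).\tag{4.1}$$
*If $f=g/\Delta_\Psi^2$ with $g\in\mathbb C[\Lambda]$, then (4.1) equals $J_{y_0}^{\Psi'}(p'g/\Delta_{\Psi'}^2)$. Here $p'\in\mathbb C[\Lambda]$ depends on $g$ only through a bound for $|\langle\cdot,\omega\rangle|$ on $\mathrm{supp}(g)$.*

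*Proof.* Every $\Psi'$-wall is the intersection of $U'$ with another $\Psi$-wall. So $y_0$ is $\Psi'$-generic.

The indicator function of $C(|B|)$ can change only if $B=B'_\pm$ for some $B'$. In that case it changes by $\chi_{C(|B'|)}(y_0)$ times the sign of $\langle|\beta_\pm|,\omega\rangle$, where $|\beta_\pm|$ is the positive root proportional to $\beta_\pm$. The product of this sign with $(-1)^{\mathrm{neg}(B'_\pm)-\mathrm{neg}(B')}$ is the sign of $\langle\beta_\pm,\omega\rangle$. This proves (4.1).

The expansion of $(\Delta_{\Psi'}/\Delta_\Psi)^2$ with respect to $B'_\pm$ does not depend on $B'$. It has finitely many terms in each $\omega$-degree, and $\Delta_{\Psi'}$ has $\omega$-degree zero. Let $p_\pm$ be a sufficiently long partial sum of this expansion. Then $\mathrm{CT}_{B'_\pm}(f)=\mathrm{CT}_{B'}(p_\pm g/\Delta_{\Psi'}^2)$. Take $p'=p_+-p_-$. ∎

**Corollary 4.4.** *If $\Psi\ne\varnothing$ and $f\in\mathbb C[\Lambda]$, then $J_y^\Psi(f)=0$.*

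*Proof.* All the $\mathrm{CT}_B(f)$ coincide, so $J_y^\Psi(f)$ is independent of $y$ by (4.1). It vanishes when the projection of $y$ lies outside the cone spanned by $\Psi\cap\Phi^+$. ∎

### 4.2 Vanishing outside the eigencone

For $\mathbf u\in W_\Psi^3$ and $\mathbf y\in E^3$, write
$$\mathbf u\mathbf y=(u_1y_1,u_2y_2,u_3y_3),\qquad \mathbf u\cdot\mathbf y=u_1y_1+u_2y_2+u_3y_3.$$
We call $\mathbf y$ *$\Psi$-generic* if all the points $\mathbf u\cdot\mathbf y$ are $\Psi$-generic. Let $\mathbf h=(h_1,h_2,h_3)$ be a triple of $\Psi$-admissible Laurent polynomials, and let $p\in\mathbb C[\Lambda]$ be arbitrary. For $\Psi$-generic $\mathbf y$, define
$$S^\Psi(\mathbf y;\mathbf h,p)=\sum_{\mathbf u\in W_\Psi^3}J^\Psi_{\mathbf u\cdot\mathbf y}\!\left(\frac{p\,(u_1h_1)(u_2h_2)(u_3h_3)}{\Delta_\Psi^2}\right).$$

The nongeneric triples form finitely many hyperplanes in $E^3$. Any path with generic endpoints can be perturbed so that it crosses them one at a time. Let $\mathbf y^0$ lie on exactly one of these hyperplanes. For each $\mathbf u$, the projection of $\mathbf u\cdot\mathbf y^0$ then lies on at most one $\Psi$-wall $U'$. With $\omega$ and $\Psi'$ as in Section 4.1, the condition for this is
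$$\langle\mathbf u\cdot\mathbf y^0,\omega\rangle=0.\tag{4.2}$$
The linear form $\mathbf y\mapsto\langle\mathbf u\cdot\mathbf y,\omega\rangle$ depends only on the coset $W_{\Psi'}^3\mathbf u$. The $\omega$-degrees of the numerator also depend only on this coset.

By Lemma 4.3, the jump of $S^\Psi$ at $\mathbf y^0$ is therefore a sum over the pairs $(U',W_{\Psi'}^3\mathbf u)$ that satisfy (4.2). Such a pair contributes
$$\pm S^{\Psi'}(\mathbf u\mathbf y^0;\mathbf u\mathbf h,pp')\tag{4.3}$$
for some $p'\in\mathbb C[\Lambda]$. Here $\mathbf u\mathbf y^0$ is $\Psi'$-generic, and the entries of $\mathbf u\mathbf h$ are $\Psi'$-admissible.

Finally, $U'^\perp=U^\perp\oplus\mathbb R\omega$, and $K_{\Psi'}$ fixes $\omega$. So if (4.2) holds and $\mathbf u\mathbf y^0\in\Gamma_{\Psi'}$, then
$$\sum_i\mathrm{Ad}(g_i)u_iy_i^0\in U^\perp\quad\text{for some }g_1,g_2,g_3\in K_{\Psi'}.\tag{4.4}$$
In particular, $\mathbf y^0\in\Gamma_\Psi$ in that case.

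**Proposition 4.5.** *If $\mathbf y$ is $\Psi$-generic and $\mathbf y\notin\Gamma_\Psi$, then $S^\Psi(\mathbf y;\mathbf h,p)=0$.*

*Proof.* We use induction on $\dim U$. For $U=0$ there is nothing to prove.

Let $U\neq0$, and let $\mathbf y^0\notin\Gamma_\Psi$ lie on exactly one of the hyperplanes. By (4.4), each contribution (4.3) has $\mathbf u\mathbf y^0\notin\Gamma_{\Psi'}$. So it vanishes by induction. Hence $S^\Psi$ is constant on each connected component of the open set $E^3\setminus\Gamma_\Psi$.

Replacing $(\mathbf y,\mathbf h)$ by $(\mathbf u\mathbf y,\mathbf u\mathbf h)$ does not change $S^\Psi$. After a small perturbation, we may therefore assume that $\mathbf y$ is $\Psi$-dominant and that each $y_i$ is $\Psi$-generic. By (E1), there is a linear form $\ell=\ell_1+\ell_2+\ell_3$ on $E^3$ which is positive at $\mathbf y$ and nonpositive on the $\Psi$-dominant triples of $\Gamma_\Psi$. One of the numbers $\ell_i(y_i)$ is positive, say $\ell_1(y_1)$. Then the ray $(Ry_1,y_2,y_3)$, $R\geq1$, does not meet $\Gamma_\Psi$.

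For large $R$, no wall separates $Ru_1y_1+u_2y_2+u_3y_3$ from $u_1y_1$. Consequently
$$S^\Psi(\mathbf y;\mathbf h,p)=\sum_{u_1\in W_\Psi}J^\Psi_{u_1y_1}\!\left(p\,(u_1h_1)\,\frac{\sum_{u_2}u_2h_2}{\Delta_\Psi}\,\frac{\sum_{u_3}u_3h_3}{\Delta_\Psi}\right).$$
Each argument is a Laurent polynomial by (3.1). So each term vanishes by Corollary 4.4. ∎

## 5 The nonzero structure constants

It remains to compare the truncated constant terms with the ordinary one. For this we use the bound on supports from Proposition 3.2.

**Lemma 5.1.** *Let the parameters be integral. Let $f=g/\Delta^2$, where $g\in\mathbb C[\Lambda]$ has support in $\xi+3Z$ for some $\xi\in E$.*

1. *If $\omega$ is dominant for the base $B$ of $\Phi$ and $\langle\xi,\omega\rangle<r(\omega)$, then $\mathrm{CT}_B(f)=0$.*
2. *If $y$ is $\Phi$-generic and lies in the interior of $\xi+Z$, then $J_y^\Phi(f)=\mathrm{CT}_{B_0}(f)$.*

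*Proof.* (1) In the expansion with respect to $B$, every term of $\Delta^{-2}$ has $\omega$-degree at most $-4r(\omega)$. Every term of $g$ has $\omega$-degree at most $\langle\xi,\omega\rangle+3r(\omega)$. So all terms of $f$ have negative $\omega$-degree.

(2) If $y\notin C(B)$, then $\langle y,\omega\rangle<0$ for some fundamental coweight $\omega$ of $B$. It follows that $\langle\xi,\omega\rangle<r(\omega)$, so $\mathrm{CT}_B(f)=0$ by (1). If $y\in C(B)\cap C(|B|)$, then $B=|B|$, so $B=B_0$. Hence $J_y^\Phi(f)=\chi_{C(B_0)}(y)\mathrm{CT}_{B_0}(f)$. This equals $\mathrm{CT}_{B_0}(f)$, since the latter vanishes when $y\notin C(B_0)$. ∎

**Theorem 5.2.** *Consider any of the families of Macdonald–Koornwinder polynomials of Section 2.2. Let $\lambda,\mu,\nu\in\Lambda$ be dominant.*

1. *If $(\lambda,\mu,\nu^*)\notin\Gamma$, then the rational function $f_{\lambda\mu}^\nu$ is identically zero.*
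2. *If $(\lambda,\mu,\nu^*)\in\Gamma$, then $f_{N\lambda,N\mu}^{N\nu}\neq0$ for some $N\geq1$.*

*Proof.* Part (2) follows from (E2) and the specialisation to Weyl characters in (P1).

For (1), put $(\lambda_1,\lambda_2,\lambda_3)=(\lambda,\mu,\nu^*)$. By Zariski density and (2.1), it suffices to prove that $\mathrm{CT}(P_{\lambda_1}P_{\lambda_2}P_{\lambda_3}\Delta)=0$ for integral parameters.

Take $h_i=h_{\lambda_i}$ from Proposition 3.2, and put
$$f_{\mathbf u}=\frac{(u_1h_1)(u_2h_2)(u_3h_3)}{\Delta^2},\qquad \mathbf y(s)=(\lambda_1+s\rho_k,\ \lambda_2+s\rho_k,\ \lambda_3+s\rho_k).$$
The sum $\sum_{\mathbf u\in W^3}f_{\mathbf u}$ is a nonzero multiple of $P_{\lambda_1}P_{\lambda_2}P_{\lambda_3}\Delta$. The numerator of $f_{\mathbf u}$ has support in $\mathbf u\cdot\mathbf y(1)+3Z$. Write $S(\mathbf y)=S^\Phi(\mathbf y;\mathbf h,1)$. By Lemma 5.1(2),
$$S(\mathbf y)=\mathrm{CT}\Bigl(\sum_{\mathbf u}f_{\mathbf u}\Bigr)\qquad\text{for generic }\mathbf y\text{ near }\mathbf y(1).$$

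Since $\Gamma_\Phi$ is closed, there is $s_0\in(0,1)$ with $\mathbf y(s_0)\notin\Gamma_\Phi$. By Proposition 4.5, $S(\mathbf y)=0$ for generic $\mathbf y$ near $\mathbf y(s_0)$. So it is enough to show that $S$ has no jumps near the segment $\{\mathbf y(s)\mid s_0\le s\le1\}$.

Choose a convex neighbourhood of this segment that consists of regular dominant triples. Take it so small that every point $\mathbf y^0$ in it admits an $s\in[s_0,1]$ with
$$|\langle\mathbf u\cdot(\mathbf y(s)-\mathbf y^0),\omega\rangle|<s_0\,r(\omega)\tag{5.1}$$
for all $\mathbf u\in W^3$ and all unit normals $\omega$ of $\Phi$-walls.

Let $\mathbf y^0$ be a point of this neighbourhood that lies on exactly one hyperplane of nongeneric triples. Consider the contribution (4.3) of a pair $(U',W_{\Psi'}^3\mathbf u)$ to the jump at $\mathbf y^0$. If $\mathbf u\mathbf y^0\notin\Gamma_{\Psi'}$, then it vanishes by Proposition 4.5.

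Suppose instead that $\mathbf u\mathbf y^0\in\Gamma_{\Psi'}$. Then (4.4) holds with $U^\perp=0$, so Lemma 2.3 applies. Together with (4.2) and (5.1), it gives
$$|\langle\mathbf u\cdot\mathbf y(1),\omega\rangle|<s_0\,r(\omega)+(1-s)\,|\langle u_1\rho_k+u_2\rho_k+u_3\rho_k,\omega\rangle|\le r(\omega).$$
The left-hand side is the same for every element $\mathbf v$ of the coset $W_{\Psi'}^3\mathbf u$. Apply Lemma 5.1(1) with the vectors $\omega$ and $-\omega$. We obtain $\mathrm{CT}_{B'_\pm}(f_{\mathbf v})=0$ for all $\mathbf v$ in the coset and all bases $B'$ of $\Psi'$. By (4.1), the contribution vanishes in this case as well.

Thus $S$ is constant on the generic points of the neighbourhood, and $\mathrm{CT}(\sum_{\mathbf u}f_{\mathbf u})=0$. ∎

*Proof of Theorems A, B and C.* For Theorem A we may assume that $n\ge2$. Restrict the Macdonald symmetric functions to $n$ variables with product one. This gives the polynomials of type $\mathrm A_{n-1}$, with the same structure constants. If $f_{\lambda\mu}^\nu(q,t)\neq0$, then $|\nu|=|\lambda|+|\mu|$. Theorem 5.2(1) provides the traceless parts of $A$ and $B$, and we add the scalar matrices $|\lambda|/n$ and $|\mu|/n$.

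By [Kl, KT], Hermitian matrices as in Theorem A exist if and only if $c_{\lambda\mu}^\nu\neq0$. Hence $f_{\lambda\mu}^\nu(q,t)\ne0$ implies $c_{\lambda\mu}^\nu\neq0$. The implications
$$c_{\lambda\mu}^\nu\neq0\ \Longrightarrow\ f_{\lambda\mu}^\nu(\vartheta)\ne0\ \Longrightarrow\ f_{\lambda\mu}^\nu(q,t)\ne0$$
follow from the specialisations in Section 1.2. This proves Theorem B.

Theorem C is Theorem 5.2 for $K=\mathrm{Spin}(2n+1)$, for which $\nu^*=\nu$. ∎

**Remark 5.3.** The vanishing in Theorem 5.2(1) passes to every specialisation and limit in which the polynomials remain defined. In particular, it holds for the Heckman–Opdam Jacobi polynomials with positive multiplicities. In type A, Theorem B and [KT] also give the saturation property: $f_{N\lambda,N\mu}^{N\nu}(q,t)\ne0$ if and only if $f_{\lambda\mu}^\nu(q,t)\neq0$. In other types we determine the cone generated by the triples with nonzero structure constant, but not which of its lattice points occur.
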